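\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{{\rm e}}
\newcommand{\ri}{{\rm i}}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}

\title{For most heights, a cylinder has Poisson pair correlation\\
unless its cross-section has nearly degenerate spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Berry--Tabor conjecture predicts Poisson statistics for the eigenvalues of
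a generic integrable system. Its pair-correlation form has been proved for flat
tori, boxes, and related models whose eigenvalues are given by a formula.

We show that a single separable variable is enough. Let $\Omega$ be \emph{any}
bounded Lipschitz domain or closed Riemannian manifold of dimension at least
two. For all $L$ outside a set of Hausdorff dimension less than one, the
cylinder $\Omega\times(0,L)$ has at least as many close pairs of eigenvalues as
a Poisson process. Its pair correlation is Poissonian if and only if $\Omega$
has few pairs of eigenvalues at the scale of the mean spacing of the cylinder.
The only input about $\Omega$ is Weyl's law with remainder.

As an application, we obtain Poisson pair correlation for cylinders over every
cross-section whose own pair correlation has no atom at zero. We also give
unconditional examples whose classical dynamics has a chaotic factor.

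\medskip\noindent
\textbf{Keywords.} Berry--Tabor conjecture, pair correlation, Laplace
eigenvalues, Weyl's law, Dirichlet polynomials, double large sieve.
\end{abstract}

\section{Introduction}

\subsection{Motivation: level statistics when only one variable separates}
\label{sec:motivation}

The fine structure of the spectrum of the Laplacian is expected to reflect the
classical dynamics. Berry and Tabor \cite{BT} conjectured that the eigenvalues
of a generic integrable system behave locally like a Poisson process. Bohigas,
Giannoni, and Schmit \cite{BGS} conjectured that those of a generic chaotic
system repel each other, like the eigenvalues of a random matrix. Cylinders lie
between the two cases: the motion along the axis is integrable, and the motion
in the cross-section is arbitrary.

Let $\Omega$ be a bounded Lipschitz domain in $\R^d$, or a smooth closed
Riemannian manifold of dimension $d$, with $d\geq2$. Let
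$0\le\mu_1\leq\mu_2\leq\dots$ be its Laplace eigenvalues. We impose Dirichlet
conditions on all boundaries. The eigenvalues of $\Omega\times(0,L)$ are
\begin{equation}\label{eq:spectrum}
\lambda_{j,k}=\mu_j+\tau k^2,\qquad j,k\geq1,\qquad \tau:=\pi^2/L^2 .
\end{equation}
The number of them below $E$ is asymptotic to $c_\tau E^{\gamma}$, where
$\gamma:=(d+1)/2$ and $c_\tau>0$. The numbers
$\xi_{j,k}:=c_\tau\lambda_{j,k}^\gamma$ therefore have mean spacing one. Their
\emph{pair correlation function} is
\begin{equation}\label{eq:R}
R_E(s):=\frac{1}{c_\tau E^\gamma}\,\#\Big\{(j,k)\neq(j',k')\,:\,
\lambda_{j,k},\lambda_{j',k'}\leq E,\ |\xi_{j,k}-\xi_{j',k'}|\leq s\Big\},
\end{equation}
where ordered pairs are counted. The pair correlation is \emph{Poissonian} if
$R_E(s)\to2s$ as $E\to\infty$ for every $s>0$.

Poisson pair correlation was proved for almost all flat two-dimensional tori by
Sarnak \cite{Sa}, for almost all flat tori of dimension at least four by
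VanderKam \cite{Va}, and for almost all rectangular tori by Blomer and Li
\cite{BL} (in each case after the trivial multiplicities are removed). Explicit
Diophantine conditions were found by Eskin, Margulis, and Mozes \cite{EMM} for
two-dimensional tori, and by Marklof \cite{Ma} for tori with a magnetic flux.
Recently such conditions were found by Kim, Marklof, and Welsh \cite{KMW} for
three-dimensional boxes, and by Lutsko \cite{Lu} for the three-particle
Sutherland model. In all these systems the eigenvalues are the values of a
quadratic polynomial at lattice points, and the proofs start from this fact.

For a general $\Omega$ there is no formula, but there is a prediction. Near
energy $E$, the spectrum \eqref{eq:spectrum} is a superposition of about
$E^{1/2}$ translates of $(\mu_j)$. A superposition of many \emph{independent}
spectra is close to a Poisson process, whatever the statistics of each of them;
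see, e.g., \cite{BR}. A rigorous random-matrix version of this prediction is
the theorem of \cite{TSKZZ} on tensor products of independent random unitary
matrices. In \eqref{eq:spectrum}, however, all the translates come from one
deterministic sequence, and there is one free parameter. Weyl's law locates
$\mu_j$ only to within about $E^{1/2}$, whereas \eqref{eq:R} concerns distances
of order $E^{(1-d)/2}$.

We are thus led to ask: \emph{for which cross-sections does a cylinder of
typical height have Poisson pair correlation?} We give a necessary and
sufficient condition.

\subsection{Statement of main results (in the setting of the Laplacian on a
cylinder)}

One obstruction is visible at once. If $\mu_j$ and $\mu_{j'}$ are extremely
close, then so are $\lambda_{j,k}$ and $\lambda_{j',k}$, for every $k$ and every
$L$. To measure this effect, let
\[
P(E,s):=\#\Big\{j\neq j'\,:\,\mu_j,\mu_{j'}\leq E,\
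|\mu_j-\mu_{j'}|\leq sE^{(1-d)/2}\Big\}.
\]
We call $(\mu_j)$ \emph{asymptotically simple} if
\begin{equation}\label{eq:S}
P(E,s)=o(E^{d/2})\quad\text{as }E\to\infty,\quad\text{for every }s>0.
\end{equation}
Here $E^{d/2}$ is the order of the number of $\mu_j\leq E$. The distance
$E^{(1-d)/2}$ is smaller than their mean spacing by a factor of order $E^{1/2}$.

\begin{theorem}[Pair correlation of cylinders for most heights]\label{thm:main}
Let $\Omega$ be as in \S\ref{sec:motivation}. There is a set of heights of
Hausdorff dimension at most $1-10^{-5}/(d+1)$, and hence of measure zero, such
that the following hold for every $L$ outside this set.

(i) For every $s>0$, $\ \liminf_{E\to\infty}R_E(s)\geq2s$.

(ii) The pair correlation of $\Omega\times(0,L)$ is Poissonian if and only if
the spectrum of $\Omega$ is asymptotically simple.
\end{theorem}

Thus level repulsion in the cross-section never survives in a cylinder of
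typical height, and the obstruction above is the only one. Some comments are in
order.

\begin{enumerate}
\item Nothing is assumed about the dynamics in $\Omega$. For example, the
theorem applies to the stadium and to negatively curved manifolds. It is a
special case of Theorem \ref{thm:abstract}, which concerns arbitrary real
sequences obeying a Weyl law. We know of no earlier result on \eqref{eq:R} for
a general cross-section.

\item The proof takes the Fourier transform in $\log\tau$. This device was used
for generic quadratic forms by Bourgain \cite{Bo} and by Blomer, Bourgain,
Radziwi\l\l, and Rudnick \cite{BBRR}. A related reduction for general real
sequences modulo one is due to Aistleitner, El-Baz, and Munsch \cite{AEM}, who
assume a bound on the additive energy. No such bound is known for $(\mu_j)$,
and we use none.

\item The variance then becomes an integral in $t$ involving
$\sum(\mu_j-\mu_{j'})^{\ri t}$ and $\sum(k'^2-k^2)^{\ri t}$. We bound it using
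(a) a power saving for the first sum that needs only Weyl's law and persists
beyond the range $|t|\ll E$ of the double large sieve (Lemma
\ref{lem:third}), and (b) the large-values estimate of Guth and Maynard
\cite{GM} for the second sum. The values that matter in (b) are those of size
about $N^{3/4}$ for a polynomial of length $N$. At this size the classical
estimates give our argument no saving.

\item Some heights must be excluded. If $\Omega$ is a rectangle and $L$ equals
one of its sides, then most eigenvalues of the cylinder are multiple. The
squares in \eqref{eq:spectrum} also matter: the harmonic-oscillator spectrum
$j+\tau k$ is an exception to Poisson statistics already noted in \cite{BT}.

\item Theorem \ref{thm:main} says nothing about higher correlations, or about
any specified height. We also do not verify \eqref{eq:S} for any individual
chaotic billiard; Part (i) does not require it.
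\end{enumerate}

\subsection{Applications to integrable and non-integrable cross-sections}

\subsubsection{Cross-sections whose pair correlation has no atom}

Let $R^\Omega_E$ be the pair correlation function of $\Omega$ itself, defined
as in \eqref{eq:R} after rescaling $(\mu_j)$ to have mean spacing one.

\begin{corollary}[Poisson statistics from the absence of an atom]\label{cor:atom}
If $\lim_{s\to0}\limsup_{E\to\infty}R_E^\Omega(s)=0$, then
$\Omega\times(0,L)$ has Poisson pair correlation for almost every $L$.
\end{corollary}

Indeed, the rescaled distance between the members of a pair counted by $P(E,s)$
is $O(sE^{-1/2})$, and so the hypothesis implies \eqref{eq:S}. The hypothesis
holds whenever $\Omega$ has Poisson or random-matrix pair correlation. Either
of the conjectures of \cite{BT,BGS} for $\Omega$ therefore implies Poisson pair
correlation for almost every cylinder over $\Omega$.

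\subsubsection{Unconditional examples with a chaotic factor}

Let $\Omega\subset(0,2\pi)^d$ be a Lipschitz domain and let $r\geq0$ be an
integer. Define the nonnegative $C^r$ potential
\begin{equation}\label{eq:V}
V(x):=\sum_{n\in\Z^d}(1+|n|)^{-r-d-1}
\big(2+a_n\cos (n\cdot x)+b_n\sin (n\cdot x)\big),
\end{equation}
where the $a_n$ and $b_n$ are independent and uniformly distributed in $[-1,1]$.

\begin{corollary}[Poisson statistics over an arbitrary billiard]\label{cor:generic}
Let $q>d(r+8)$. For almost every $V$ and almost every $(L_1,\dots,L_q)$, the
Dirichlet eigenvalues of $-\Delta+V(x)$ on
$\Omega\times(0,L_1)\times\dots\times(0,L_q)$ have Poisson pair correlation.
\end{corollary}

The potential does not affect the high-energy classical dynamics, which has the
billiard flow of $\Omega$ as a factor. Corollary \ref{cor:generic} is proved in
Appendix \ref{app:gaps}.

\section{Recap of Weyl laws and of estimates for Dirichlet polynomials}

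We write $a\lesssim b$ if $a\leq Cb$ with $C$ independent of the large
parameters. An estimate containing $\eps$ holds for every $\eps>0$, with $C$
depending on $\eps$.

\subsection{Abstract framework}

From now on, $d\geq2$ and $0\leq\mu_1\leq\mu_2\leq\dots$ is any sequence such
that, for some $c_0>0$,
\begin{equation}\label{eq:W}
\#\{j:\mu_j\leq E\}=c_0E^{d/2}+O\big(E^{(d-1)/2+\eps}\big),\qquad E\geq1 .
\end{equation}
We define $\lambda_{j,k}$, $\xi_{j,k}$, $R_E$, and $P$ as above. Summation over
$k$ shows that $(\lambda_{j,k})$ satisfies \eqref{eq:W} with $d+1$ in place of
$d$, and with leading term
\begin{equation}\label{eq:ctau}
c_\tau E^\gamma=c_0\int_0^\infty(E-\tau\theta^2)_+^{d/2}\rd\theta .
\end{equation}

\subsection{Cross-sections fitting in the framework}\label{sec:fit}

On a closed manifold, \eqref{eq:W} holds with $\eps=0$ \cite{Ho68}. For the
Dirichlet Laplacian on a bounded Lipschitz domain it holds with Courant's
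remainder $O(E^{(d-1)/2}\log E)$; see \cite{Co,NS}. A bounded nonnegative
potential moves each eigenvalue by $O(1)$, and so preserves \eqref{eq:W}.

\subsection{Mean values and large values}

All measures below are nonnegative. For a finite measure $\nu$ on $\R^n$ and
$\Lambda>0$, let
\[
\cC_\nu(\Lambda):=(\nu\otimes\nu)\big\{(X,X'):|X-X'|_\infty\leq1/\Lambda\big\}.
\]
If $\R^n$ is partitioned into a grid of cubes $Q$ of side $1/\Lambda$, then
$\sum_Q\nu(Q)^2\leq\cC_\nu(\Lambda)$. By the Cauchy--Schwarz inequality, it
follows that
\begin{equation}\label{eq:shift}
(\nu\otimes\nu)\big\{|X-X'-c|_\infty\leq a/\Lambda\big\}\lesssim
a^n\,\cC_\nu(\Lambda)\qquad\text{for all }c\in\R^n,\ a\geq1 .
\end{equation}
We use the two mean-value estimates
\begin{equation}\label{eq:mean}
\int_{-U}^U\Big|\int_\R\re^{\ri tX}\rd\nu(X)\Big|^2\rd t\lesssim U\cC_\nu(U),
\qquad
\int_{-U}^U\Big|\sum_{n\leq N}b_nn^{\ri t}\Big|^2\rd t\lesssim
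(U+N)\sum_{n\leq N}|b_n|^2 .
\end{equation}
The first follows by inserting the weight $(\sin(t/2U)/(t/2U))^2$, whose Fourier
transform is $O(U)$ and is supported in $[-1/U,1/U]$. The second is
\cite[Theorem 9.1]{IK}.

\begin{theorem}[Large values of Dirichlet polynomials
{\cite[Proposition 12.1]{GM}}]\label{thm:GM}
Let $|b_n|\leq1$, $Y^{5/6}\leq N\leq Y$, and $\sigma\geq7/10$. If
$|\sum_{N\leq n\leq2N}b_nn^{\ri t}|\geq N^\sigma$ at every point of a
$1$-separated set $\mathcal W\subset[0,Y]$, then
\[
\#\mathcal W\lesssim Y^\eps\Big(N^{2-2\sigma}+Y^{1/2}N^{3-4\sigma}
+Y^{(30\sigma-21)/5}N^{(46-60\sigma)/5}\Big).
\]
\end{theorem}

\begin{lemma}[Contribution of large values to the mean square]\label{lem:large}
Let $m$ be large and let $B(t)=m^{-2}\sum_{N\leq n\leq2N}b_nn^{\ri t}$, with
$1\leq N\lesssim m^2$ and $|b_n|\lesssim m^\eps$. If $U\geq m^{2.1}$, then
\[
\int_{\{|t|\leq2U,\ |B(t)|\geq m^{-0.51}\}}|B(t)|^2\rd t\lesssim
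U\,m^{-2.03+\eps}.
\]
\end{lemma}

\begin{proof}
Multiplying $B$ by $\lceil m^2/N\rceil^{\ri t}$, we may assume that $N$ is
comparable to $m^2$. Let $Y:=m^{2.1}$, so that $Y^{5/6}\leq N\leq Y$. Cover
$[-2U,2U]$ by $O(U/Y)$ intervals of length $Y$. A translation in $t$ changes
only the phases of the $b_n$, so Theorem \ref{thm:GM} applies on each interval.
Normalising the coefficients costs a factor $m^\eps$.

Let $\sigma\geq0.745$. The part of one interval on which
$m^{2\sigma-2}\leq|B|\leq m^{2\sigma-2+\eps}$ contributes at most
\[
m^{O(\eps)}\big(1+m^{3.05-4\sigma}+m^{5.58-7.4\sigma}\big)
\lesssim m^{0.07+O(\eps)}.
\]
Since $|B|\lesssim m^\eps$, we need only $O(1/\eps)$ values of $\sigma$.
Multiplying by $U/Y$ gives the result.
\end{proof}

\section{Bilinear estimates for sequences with no known structure}

The first lemma is the double large sieve of Bombieri and Iwaniec \cite{BI} for
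a nonlinear phase. It follows from H\"ormander's argument for oscillatory
integral operators \cite{Ho73}, and we include the proof.

\begin{lemma}[Double large sieve]\label{lem:sieve}
Let $\cK\subset\R^n\times\R^n$ be compact, and let $\Phi(X,Y)$ be real and
smooth near $\cK$, with $\det\partial_X\partial_Y\Phi\neq0$ on $\cK$. If
$\operatorname{supp}\nu\times\operatorname{supp}\nu'\subset\cK$ and
$\Lambda\geq1$, then
\[
\Big|\iint\re^{\pm\ri\Lambda\Phi}\rd\nu\rd\nu'\Big|^2\lesssim
\Lambda^n\,\cC_\nu(\Lambda)\,\cC_{\nu'}(\Lambda),
\]
with a constant depending only on $\cK$ and $\Phi$.
\end{lemma}

\begin{proof}
We treat the plus sign. By cutting the measures into boundedly many pieces, we
may assume that they are supported in small balls, and that
$|\nabla_X\Phi(X,Y)-\nabla_X\Phi(X,Y')|\gtrsim|Y-Y'|$ on the doubles of these
balls. Let $\chi$ be a cut-off equal to one on the first ball and supported in
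its double. Set
\[
G(X):=\chi(X)\int\re^{\ri\Lambda\Phi(X,Y)}\rd\nu'(Y).
\]
For a multi-index $a$ with $|a|\leq n$, the function
$\Lambda^{-|a|}\partial^aG$ is an integral of the same form, with an amplitude
whose derivatives are bounded independently of $\Lambda$. We expand its squared
norm, integrate by parts $n+1$ times in $X$, and apply \eqref{eq:shift}. This
gives
\[
\|\Lambda^{-|a|}\partial^aG\|_{L^2}^2\lesssim
\iint(1+\Lambda|Y-Y'|)^{-n-1}\rd\nu'(Y)\rd\nu'(Y')\lesssim\cC_{\nu'}(\Lambda).
\]
Sobolev embedding on grid cubes $Q$ of side $1/\Lambda$ now yields
$\sum_Q\sup_Q|G|^2\lesssim\Lambda^n\cC_{\nu'}(\Lambda)$. To conclude, note that
$|\int G\rd\nu|^2\leq\sum_Q\nu(Q)^2\sum_Q\sup_Q|G|^2$.
\end{proof}

For measures on $\R$ that are spread out only down to the scale $1/m$, Lemma
\ref{lem:sieve} gives no saving once $\Lambda\geq m^2$. For the phase
$\log(x-y)$, the next lemma extends the range to $m^3$. It resembles van der
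Corput's third-derivative test, but no translation invariance is available. We
difference in both variables, which produces a cross-ratio, and then apply Lemma
\ref{lem:sieve} in dimension two. (The nonlinearity of this phase is also
exploited, for limit sets of Fuchsian groups, by Bourgain and Dyatlov
\cite{BD}.)

\begin{lemma}[A third-derivative test for arbitrary measures]\label{lem:third}
Let $J_1,J_2$ be intervals such that $1\leq x-y\leq2$ for all $x\in J_1$ and
$y\in J_2$. Let $\alpha_i$ be a measure on $J_i$ such that
$\alpha_i(I)\leq|I|$ for all intervals $I$ with $|I|\geq1/m$. Then
$D(t):=\iint(x-y)^{\ri t}\rd\alpha_1(x)\rd\alpha_2(y)$ satisfies
\[
|D(t)|^2\lesssim|t|^{-1/16}+\big(|t|/m^3\big)^{1/8}
\qquad\text{for }1\leq|t|\leq m^3,
\]
with an absolute constant.
\end{lemma}

\begin{proof}
We may assume that $t>0$ and, after a translation, that $J_2\subset[0,1]$. Let
\[
M:=\min(m,t^{1/2}),\qquad \ell:=(Mt)^{-1/4}.
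\]
Then $M^2\leq t\leq M^3$, $\ 1/M\leq\ell\leq1$, and $t\ell^2\leq M$.

Partition each $J_i$ into $O(1/\ell)$ intervals $I_i$ of length at most $\ell$.
Let $D_{I_1,I_2}$ be the corresponding parts of $D(t)$. By H\"older's
inequality, $|D(t)|^4\lesssim\ell^{-6}\sum|D_{I_1,I_2}|^4$. By two applications
of the Cauchy--Schwarz inequality,
\[
|D_{I_1,I_2}|^4\leq\ell^4\int_{I_1^2\times I_2^2}\re^{\ri t\Psi}
\rd\alpha_1(x)\rd\alpha_1(x')\rd\alpha_2(y)\rd\alpha_2(y'),
\qquad
\Psi:=\log\frac{(x-y)(x'-y')}{(x'-y)(x-y')},
\]
and the integral is nonnegative. Write $h_1=x'-x$ and $h_2=y'-y$. Let $\nu_i$ be
the measure $\sum_{I_i}\alpha_i|_{I_i}\otimes\alpha_i|_{I_i}$, in the coordinates
$(x,h_1)$ and $(y,h_2)$ respectively. We have shown that
\begin{equation}\label{eq:fourth}
|D(t)|^4\lesssim\ell^{-2}\Big|\iint\re^{\ri t\Psi}\rd\nu_1\rd\nu_2\Big|.
\end{equation}
For $H\geq1/M$ we have $\nu_i\{|h_i|\leq H\}\lesssim H$. In particular, $\nu_i$
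has mass $O(\ell)$. Moreover,
\[
\Psi=\int_0^{h_1}\!\!\int_0^{h_2}\frac{\rd b\rd a}{(x+a-y-b)^2}
=\frac{h_1h_2}{(x-y)^2}+O(\ell^3).
\]
Dropping the remainder changes the right-hand side of \eqref{eq:fourth} by
$O(t\ell^3)$. The region where $\min(|h_1|,|h_2|)\leq1/M$ contributes
$O(1/(M\ell))$.

Divide what is left into the regions $H_i/2<|h_i|\leq H_i$, where
$H_i\in\{2/M,4/M,\dots\}$ and $H_i\leq2\ell$. On one such region put
$h_i=H_ip_i$. The phase becomes $\Lambda\Phi$, where
\[
\Lambda:=tH_1H_2\in[1,4M],\qquad
\Phi:=\frac{p_1p_2}{(x-y)^2},\qquad
\det\frac{\partial^2\Phi}{\partial(x,p_1)\,\partial(y,p_2)}
=-\frac{2p_1p_2}{(x-y)^6}.
\]
The determinant does not vanish, since $1/2\leq|p_i|\leq1$.

Consider a square of side $2/\Lambda$ in the variables $(x,p_1)$. It confines
$x$ to an interval of $\alpha_1$-measure $O(1/\Lambda)$, because
$\Lambda\leq4M$. For fixed $x$, it confines $x'$ to an interval of length
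$2H_1/\Lambda=2/(tH_2)\leq1/M$. The square thus has measure $O(1/(\Lambda M))$.
Hence this piece of $\nu_1$ has $\cC(\Lambda)\lesssim H_1/(\Lambda M)$, and
similarly for $\nu_2$.

By Lemma \ref{lem:sieve} with $n=2$, the integral over the region is
$O((H_1H_2)^{1/2}/M)$. The sum over $H_1$ and $H_2$ is $O(\ell/M)$. Therefore
\[
|D(t)|^4\lesssim t\ell^3+\frac1{M\ell}=2\big(t/M^3\big)^{1/4},
\]
and the result follows from the definition of $M$.
\end{proof}

\section{Pair correlation away from exceptional heights (including the proof of
Theorem \ref{thm:main})}

Write $R_E=R_E^{=}+R_E^{\neq}$, where $R_E^=$ counts the pairs in \eqref{eq:R}
with $k=k'$, and $R_E^{\neq}$ counts those with $k\neq k'$.

\begin{theorem}[Analogue of Theorem \ref{thm:main} for general sequences]
\label{thm:abstract}
Assume \eqref{eq:W}. There is a set $\cE\subset(0,\infty)$ of Hausdorff
dimension at most $1-10^{-5}/(d+1)$ such that the following hold for all
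$\tau\notin\cE$.

(i) For every $s>0$, $\ \liminf_{E\to\infty}R_E(s)\geq2s$.

(ii) $R_E(s)\to2s$ for every $s>0$ if and only if \eqref{eq:S} holds.

(iii) If $P(E,1)\lesssim E^{d/2+\eps}$, then $R_E^{\neq}(s)\to2s$ for every
$s>0$.
\end{theorem}

Theorem \ref{thm:main} follows from this result and \S\ref{sec:fit}, since the
map $L\mapsto\pi^2/L^2$ preserves Hausdorff dimension. To prove Theorem
\ref{thm:abstract} we bound a variance, use the bound to define $\cE$, and then
count pairs for $\tau\notin\cE$.

\subsection{The variance estimate}

Let $m$ be a large real number, which plays the role of $E^{1/2}$, and set
\[
T:=m^{d+1},\qquad\kappa:=10^{-4}.
\]
Define
\[
\alpha:=m^{-d}\sum_{\mu_j\leq m^2}\delta_{\mu_j/m^2},\qquad
\beta:=m^{-2}\sum_{\substack{a,b\geq1\\ a\equiv b\ ({\rm mod}\ 2)}}
\delta_{(a/m,\,b/m)}.
\]
A pair $(j,k),(j',k')$ with $k<k'$ and $\mu_j,\mu_{j'}\le m^2$ contributes mass
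$T^{-2}$ to $\alpha\otimes\alpha\otimes\beta$ at the point
\begin{equation}\label{eq:coords}
(x,y,u,v)=\Big(\frac{\mu_j}{m^2},\frac{\mu_{j'}}{m^2},
\frac{k'-k}m,\frac{k'+k}m\Big).
\end{equation}
In these variables,
\begin{equation}\label{eq:z}
z:=T(x-y-\tau uv)=m^{d-1}(\lambda_{j,k}-\lambda_{j',k'}).
\end{equation}

Let $\rho(x):=\frac d2c_0x^{d/2-1}$ on $[0,1]$, and $\rho:=0$ elsewhere. This
function is bounded because $d\geq2$. By \eqref{eq:W},
\begin{equation}\label{eq:disc}
\alpha(I)=\int_I\rho(x)\rd x+O(m^{-1+\eps})
\qquad\text{uniformly in intervals }I.
\end{equation}
The main terms are expressed through the measure $\omega_\tau$ given by
\[
\int f\rd\omega_\tau:=\frac12\iiint_{u,v>0}
f(y+\tau uv,y,u,v)\,\rho(y+\tau uv)\rho(y)\rd y\rd u\rd v .
\]

We call $m$ \emph{regular} if $\cC_\alpha(T)\leq m^{\kappa-d}$, that is, if
\begin{equation}\label{eq:regular}
P(m^2,1)+\#\{j:\mu_j\leq m^2\}\leq m^{d+\kappa}.
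\end{equation}
For regular $m$, \eqref{eq:shift} and the monotonicity of $\cC_\alpha$ give
\begin{equation}\label{eq:collision}
\cC_\alpha(U)\lesssim m^{1+\kappa}/U\qquad\text{for }1\leq U\lesssim T.
\end{equation}

Fix an integer $A\geq2$. A product of intervals
$Q=J_1\times J_2\times I_1\times I_2\subset[0,1]^2\times(0,2A]^2$ is
\emph{admissible} if each of $x-y$ and $uv$ is positive on $Q$ and varies there
by at most a factor of two. A \emph{test function} is a continuous real function
$\phi(\zeta)=O((1+|\zeta|)^{-2})$ whose Fourier transform
$\widehat\phi(t)=\int\phi(\zeta)\re^{-\ri t\zeta}\rd\zeta$ has compact support.

\begin{proposition}[Variance of the number of pairs in a box]\label{prop:variance}
Let $m$ be regular, $Q$ admissible, $\phi$ a test function, and
$m\leq\Theta\leq4A^2T$. Then, for all $\tau>0$,
\begin{equation}\label{eq:F}
\Theta\int_Q\phi\Big(\Theta\log\frac{x-y}{\tau uv}\Big)
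\rd(\alpha\otimes\alpha\otimes\beta)
=\widehat\phi(0)\int_Q\tau uv\rd\omega_\tau+O(m^{-1/4})+G(\log\tau),
\end{equation}
where
\begin{equation}\label{eq:G}
\|G\|_{L^2(\R)}^2+T^{-2}\|G'\|_{L^2(\R)}^2\lesssim m^{-1/100}.
\end{equation}
The constants are independent of $m$, $Q$, $\Theta$, and $\tau$.
\end{proposition}

\begin{proof}
By Fourier inversion, the left-hand side of \eqref{eq:F} equals
\begin{equation}\label{eq:mellin}
\frac1{2\pi}\int_\R\widehat\phi(t/\Theta)\,D(t)\overline{B(t)}\,
\tau^{-\ri t}\rd t,
\end{equation}
where
\[
D(t):=\iint_{J_1\times J_2}(x-y)^{\ri t}\rd\alpha(x)\rd\alpha(y),
\qquad
B(t):=\int_{I_1\times I_2}(uv)^{\ri t}\rd\beta .
\]
Let $G(\log\tau)$ be the part of \eqref{eq:mellin} with $|t|>m^{1/4}$.

\emph{Step 1: the range $|t|\leq m^{1/4}$.}
Define $D_\infty$ and $B_\infty$ by replacing $\alpha$ with $\rho(x)\rd x$ and
$\beta$ with $\frac12\rd u\rd v$. By admissibility, $(x-y)^{\ri t}$ and
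$(uv)^{\ri t}$ have variation $O(|t|)$ in each variable. Partial summation in
one variable at a time, using \eqref{eq:disc} for $\alpha$ and treating the two
parity classes in $\beta$ separately, gives
\[
|D-D_\infty|+|B-B_\infty|\lesssim(1+|t|)\,m^{-1+\eps}.
\]
All four functions are bounded. Direct integration shows that
$|B_\infty(t)|\lesssim(1+|t|)^{-2}$, and the decay of $\phi$ implies that
$|\widehat\phi(t)-\widehat\phi(0)|\lesssim|t|^{1/2}$. This range therefore
contributes
\[
\frac{\widehat\phi(0)}{2\pi}\int_\R D_\infty(t)\overline{B_\infty(t)}\,
\tau^{-\ri t}\rd t+O(m^{-1/4}).
\]
The integrable function $D_\infty\overline{B_\infty}$ is the characteristic
function of the image of the measure $\frac12\rho(x)\rho(y)\rd x\rd y\rd u\rd v$
on $Q$ under the map $\log((x-y)/(uv))$. The substitution $x=y+\tau uv$ shows
that this image has density $\int_Q\tau uv\rd\omega_\tau$ at the point
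$\log\tau$. The density is continuous by dominated convergence. Fourier
inversion now gives the main term in \eqref{eq:F}.

\emph{Step 2: reduction to dyadic ranges.}
The integrand in \eqref{eq:mellin} vanishes unless $|t|\lesssim T$. By
Plancherel's theorem, \eqref{eq:G} follows once we show that
\begin{equation}\label{eq:dyadic}
\mathcal I(U):=\int_{U\leq|t|\leq2U}|D(t)|^2|B(t)|^2\rd t\lesssim m^{-1/80+\eps}
\qquad\text{for }m^{1/4}\leq U\lesssim T.
\end{equation}
Up to a factor of modulus one, $B(t)=m^{-2}\sum_{N\leq n\leq2N}b_nn^{\ri t}$.
Here $N\lesssim m^2$, and $b_n$ lies between zero and the number of divisors of
$n$, so that $b_n\lesssim m^\eps$.

To estimate $D$, we dilate $x$ and $y$ by the factor
$1/\inf_Q(x-y)\geq1$, so that $1\leq x-y\leq2$. The dilation preserves $|D|$. It
increases neither $\cC_\alpha(U)$ nor the largest mass of an interval of given
length. By \eqref{eq:disc}, this mass is $O(m^\eps|I|)$ for $|I|\geq1/m$.

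\emph{Step 3: the range $m^{1/4}\leq U\leq m^{2.1}$.}
Lemma \ref{lem:third} and the second bound in \eqref{eq:mean} give
\[
\mathcal I(U)\lesssim m^\eps\Big(1+\frac U{m^2}\Big)
\Big(U^{-1/16}+\Big(\frac U{m^3}\Big)^{1/8}\Big).
\]
The four products are at most $m^{-1/64}$, $m^{-9/80}$, $m^{-1/32}$, and
$m^{-1/80}$.

\emph{Step 4: the range $m^{2.1}\leq U\lesssim T$.}
Lemma \ref{lem:sieve}, with $n=1$ and $\Phi=\log(x-y)$, and
\eqref{eq:collision} give
\begin{equation}\label{eq:sup}
\sup_{U\leq|t|\leq2U}|D(t)|^2\lesssim U\cC_\alpha(U)^2\lesssim m^{2+2\kappa}/U.
\end{equation}
If $|\log(x-y)-\log(x'-y')|\leq1/U$, then $|x-x'-(y-y')|\leq2/U$. We apply the
first bound in \eqref{eq:mean}, and then \eqref{eq:shift} for fixed $y$ and
$y'$, to obtain
\begin{equation}\label{eq:L2}
\int_{|t|\leq2U}|D(t)|^2\rd t\lesssim U\cC_\alpha(U)\lesssim m^{1+\kappa}.
\end{equation}
On the set where $|B|<m^{-0.51}$ we use \eqref{eq:L2}. On its complement we use
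\eqref{eq:sup} and Lemma \ref{lem:large}. The outcome is
\[
\mathcal I(U)\lesssim m^{-0.02+\kappa}+m^{-0.03+2\kappa+\eps},
\]
which completes the proof of \eqref{eq:dyadic}.
\end{proof}

\subsection{The exceptional set}

Pairs with $k'-k$ much smaller than $m$ are controlled by their mean alone. Let
$\cN_s(\tau)$ be the number of $(j,k,j',k')$ such that
\[
\mu_j,\mu_{j'}\leq m^2,\qquad k<k'\leq Am,\qquad k'-k\leq m^{1-\kappa},\qquad
|\lambda_{j,k}-\lambda_{j',k'}|\leq sm^{1-d}.
\]

\begin{lemma}[Pairs with nearby axial indices]\label{lem:near}
For fixed $s>0$, the set of $\tau\in[1/A,A]$ with
$\cN_s(\tau)>Tm^{-\kappa/2}$ is covered by $O(Tm^{-\kappa/2})$ intervals of
length $1/T$.
\end{lemma}

\begin{proof}
Put $a=k'-k$ and $b=k'+k$. A given quadruple is counted for a set of $\tau$ of
measure at most $2sm^{1-d}/(ab)$. This set meets $[1/A,A]$ only if
$|\mu_j-\mu_{j'}|\lesssim ab$. By \eqref{eq:disc}, the number of such $(j,j')$
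is $O(m^{2d}(ab\,m^{-2}+m^{-1+\eps}))$. Hence
\begin{equation}\label{eq:first}
\int_{1/A}^A\cN_s(\tau)\rd\tau\lesssim
T\sum_{a\leq m^{1-\kappa}}\ \sum_{b\leq2Am}
\Big(\frac1{m^2}+\frac{m^{-1+\eps}}{ab}\Big)\lesssim Tm^{-\kappa}.
\end{equation}
If $|\tau-\tau'|\leq1/T$, then $\cN_s(\tau)\leq\cN_{s+A^2}(\tau')$. By Markov's
inequality and \eqref{eq:first} with $s+A^2$ in place of $s$, the
$1/T$-neighbourhood in $[1/A,A]$ of the set in the statement has measure
$O(m^{-\kappa/2})$. The result follows.
\end{proof}

Partition $[0,1]^2\times(0,2A]^2$ into cubes of side $1/\lceil m^{3\kappa}\rceil$.
Let $\cQ_m$ consist of the cubes on which
\[
u,v\geq m^{-\kappa}/2\qquad\text{and}\qquad x-y\geq m^{-2\kappa}/(4A).
\]
There are $O(m^{12\kappa})$ such cubes, and they are admissible when $m$ is
large. For $Q\in\cQ_m$, let $p_Q:=\inf_Quv$. Then
\begin{equation}\label{eq:pQ}
p_Q\gtrsim m^{-2\kappa}\qquad\text{and}\qquad
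uv=p_Q\big(1+O(m^{-2\kappa})\big)\quad\text{on }Q.
\end{equation}

For regular $m$, let $G_Q$ be the function given by Proposition
\ref{prop:variance} with $\Theta=Tp_Q$. Partition $\R$ into intervals $I$ of
length $1/T$. By Sobolev embedding and \eqref{eq:G},
$\sum_I\sup_I|G_Q|^2\lesssim Tm^{-1/100}$. Consequently, the set
\begin{equation}\label{eq:bad}
\big\{\tau\in[1/A,A]:\ |G_Q(\log\tau)|>m^{-15\kappa}
\text{ for some }Q\in\cQ_m\big\}
\end{equation}
is covered by $O(Tm^{42\kappa-1/100})=O(Tm^{-\kappa/2})$ intervals of length
$1/T$.

The indicator function of any bounded interval has a majorant and a minorant
that are test functions and whose integrals are arbitrarily close. (These are
the Beurling--Selberg functions; see \cite{Vaa}.) Fix a countable family
$\mathcal F$ of test functions that provides such approximations for all
intervals with rational endpoints.

From now on, $m$ runs through the sequence $m_i:=\re^{\sqrt i}$. Note that
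$m_{i+1}/m_i\to1$, and that $\sum_im_i^{-c}<\infty$ for every $c>0$. For
integers $A\geq2$ and $s\geq1$, and for $\phi\in\mathcal F$, consider the $\tau$
that lie in \eqref{eq:bad} or in the set of Lemma \ref{lem:near} for infinitely
many regular $m_i$. Let $\cE$ be the union of these countably many sets. With
$\delta:=10^{-5}/(d+1)$ and $T_i:=m_i^{d+1}$,
\[
\sum_iT_im_i^{-\kappa/2}\,T_i^{-(1-\delta)}=\sum_im_i^{-4\cdot10^{-5}}<\infty.
\]
Hence $\cE$ has Hausdorff dimension at most $1-\delta$.

\subsection{Counting pairs with different axial indices}

For $0<a<b<1$, let $N_m(a,b,s)$ be the number of $(j,k,j',k')$ such that
\[
k<k',\qquad am^2<\lambda_{j',k'}\leq bm^2,\qquad|\xi_{j,k}-\xi_{j',k'}|\leq s.
\]

\begin{proposition}[Poisson asymptotics at regular scales]\label{prop:count}
If $\tau\notin\cE$ and $m\to\infty$ through regular members of $(m_i)$, then
\[
T^{-1}N_m(a,b,s)\longrightarrow s\,c_\tau(b^\gamma-a^\gamma).
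\]
\end{proposition}

\begin{proof}
Choose $A$ with $\tau\in[1/A,A]$. Restrict $T\alpha\otimes\alpha\otimes\beta$ to
the union of the cubes in $\cQ_m$. Let $\Pi_m$ be the image of this measure
under $(x,y,u,v)\mapsto(x,y,u,v,z)$, with $z$ as in \eqref{eq:z}. We claim that,
for every bounded interval $Z$,
\begin{equation}\label{eq:l1}
\sum_{Q\in\cQ_m}\big|\Pi_m(Q\times Z)-|Z|\,\omega_\tau(Q)\big|\longrightarrow0.
\end{equation}

On $Q$, let $\zeta:=Tp_Q\log((x-y)/(\tau uv))$. Then
$z=T\tau uv(\re^{\zeta/(Tp_Q)}-1)$. This expression increases with $\zeta$ and,
by \eqref{eq:pQ}, equals $\tau\zeta+o(1)$ for bounded $\zeta$, uniformly in $Q$.
Given $\eta>0$, we can therefore choose $\phi_\pm\in\mathcal F$ such that
\[
\big|\tau\widehat\phi_\pm(0)-|Z|\big|\leq\eta\qquad\text{and}\qquad
\phi_-(\zeta)\leq\mathbf 1_Z(z)\leq\phi_+(\zeta)\quad\text{for large }m.
\]
We divide \eqref{eq:F} by $p_Q$, and use \eqref{eq:pQ} and the fact that
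$\tau\notin\cE$. For large regular $m$, this gives
\[
T\int_Q\phi_\pm(\zeta)\rd(\alpha\otimes\alpha\otimes\beta)
=(1+o(1))\,\tau\widehat\phi_\pm(0)\,\omega_\tau(Q)+O(m^{-13\kappa}).
\]
The sum of the last terms over $\cQ_m$ is $O(m^{-\kappa})$, and
$\sum_Q\omega_\tau(Q)$ is bounded. Since $\eta$ is arbitrary, \eqref{eq:l1}
follows.

The cubes shrink, and $\omega_\tau$-almost every point of
$[0,1]^2\times[0,2A]^2$ lies in one of them for all large $m$. Thus
\eqref{eq:l1} implies that
\begin{equation}\label{eq:vague}
\Pi_m\longrightarrow\omega_\tau\otimes{\rm d}z\qquad
\text{vaguely on }[0,1]^2\times[0,2A]^2\times\R.
\end{equation}

Now consider a quadruple counted by $N_m(a,b,s)$. Since $a>0$, it has $z=O(1)$.
Since $b<1$, both eigenvalues are at most $m^2$ when $m$ is large, and so
$k'\leq Am$. The quadruples with $u\leq m^{-\kappa}$ number $o(T)$, by the
definition of $\cE$. The others have $v>u>m^{-\kappa}$ and
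$x-y=\tau uv+O(1/T)$, so their points \eqref{eq:coords} lie in cubes of $\cQ_m$.
Conversely, every atom of $\Pi_m$ with $u<v$ comes from quadruples with
$1\leq k<k'$.

Put $w:=\lambda_{j',k'}/m^2=y+\tau(u+v)^2/4$. For $a\leq w\leq b$ and bounded
$z$,
\[
\xi_{j,k}-\xi_{j',k'}=\rho_\tau(w)\,z+o(1),\qquad
\rho_\tau(w):=\gamma c_\tau w^{\gamma-1}
=\int_0^\infty\rho(w-\tau\theta^2)\rd\theta,
\]
where the last equality is the derivative of \eqref{eq:ctau}. The sets
$\{u<v,\ a<w\leq b,\ \rho_\tau(w)|z|\leq s\}$ are bounded, and their boundaries
are null for the limit measure. We apply \eqref{eq:vague} to them with $s$
slightly increased and slightly decreased. With the substitution
$\theta=(v-u)/2$, $\theta'=(v+u)/2$, we find that
\begin{align*}
T^{-1}N_m(a,b,s)\longrightarrow{}&\int_a^b\frac{2s}{\rho_\tau(w)}
\iint_{0<\theta<\theta'}\rho(w-\tau\theta^2)\,\rho(w-\tau\theta'^2)
\rd\theta\rd\theta'\rd w\\
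={}&s\int_a^b\rho_\tau(w)\rd w=s\,c_\tau(b^\gamma-a^\gamma).\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{thm:abstract}}

Fix $\tau\notin\cE$. We begin with a lower bound for $R_E^=$. Let $0<\eta<1/2$
and $E/2\leq E'\leq(1-\eta)E$. Take a pair counted by $P(E',s)$ and any
$k\leq(\eta E/\tau)^{1/2}$. Then $\lambda_{j,k},\lambda_{j',k}\leq E$ and
$|\xi_{j,k}-\xi_{j',k}|\leq C_\tau s$, where $C_\tau:=2^d\gamma c_\tau$. Hence,
for large $E$,
\begin{equation}\label{eq:diag}
R_E^=(C_\tau s)\gtrsim\eta^{1/2}E^{-d/2}P(E',s).
\end{equation}

\emph{Proof of Part (i).}
It suffices to prove the following statement:
\begin{equation}\label{eq:dichotomy}
\liminf R_E^{\neq}(s)\geq2s\quad
\text{along every sequence $E\to\infty$ on which $R_E^=(s)$ is bounded.}
\end{equation}
Let $m$ be the largest $m_i$ with $m^2\leq(1-\eta)E$, so that
$m^2/E\to1-\eta$. If $m$ is not regular, then \eqref{eq:shift} and the failure
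of \eqref{eq:regular} give
\[
P(m^2,s/C_\tau)+O(m^d)\gtrsim m^{d+\kappa}.
\]
By \eqref{eq:diag}, it follows that $R_E^=(s)\gtrsim m^\kappa$. Along a sequence
as in \eqref{eq:dichotomy}, $m$ is therefore eventually regular. Proposition
\ref{prop:count} then gives
\[
R_E^{\neq}(s)\geq\frac{2N_m(\eta,1-\eta,s)}{c_\tau E^\gamma}
\longrightarrow2s(1-\eta)^\gamma\big((1-\eta)^\gamma-\eta^\gamma\big).
\]
Letting $\eta\to0$ proves \eqref{eq:dichotomy}.

\emph{Proof of Part (iii).}
By the hypothesis, all large $m$ are regular. Let $N(E)$ be the number of pairs
with $k<k'$, $\lambda_{j',k'}\leq E$, and $|\xi_{j,k}-\xi_{j',k'}|\leq s$. Let
$m$ be the smallest $m_i$ with $m^2\geq2E$. For small $\eta$ and large $E$,
\[
N_m\big(\tfrac14+\eta,\tfrac12-\eta,s\big)\leq N(E)-N(E/2)\leq
N_m\big(\tfrac14-\eta,\tfrac12+\eta,s\big).
\]
By Proposition \ref{prop:count},
$N(E)-N(E/2)\sim sc_\tau(1-2^{-\gamma})E^\gamma$. Summing over dyadic ranges, we
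obtain $N(E)\sim sc_\tau E^\gamma$. For large $E$ we have
\[
2N((1-\eta)E)\leq c_\tau E^\gamma R_E^{\neq}(s)\leq2N(E),
\]
and so $R_E^{\neq}(s)\to2s$.

\emph{Proof of Part (ii).}
Assume \eqref{eq:S}. By Part (iii), $R_E^{\neq}(s)\to2s$. Consider the pairs
with $k=k'$ and $|\xi_{j,k}-\xi_{j',k}|\leq s$ whose larger eigenvalue lies in
$(E/2,E]$. They satisfy $|\mu_j-\mu_{j'}|\leq s'E^{(1-d)/2}$, for some $s'$
independent of $E$. Their number is thus at most
$(E/\tau)^{1/2}P(E,s')=o(E^\gamma)$. Summing over dyadic ranges gives
$R_E^=(s)\to0$, and hence $R_E(s)\to2s$.

Conversely, assume that $R_E(s)\to2s$ for every $s$. Then $R_E^=(s)$ is
bounded, and \eqref{eq:dichotomy} forces $R_E^=(s)\to0$ for every $s$. Now
\eqref{eq:S} follows from \eqref{eq:diag} with $E'=E/2$. \qed

\appendix
\section{Eigenvalue gaps for typical potentials and the proof of Corollary
\ref{cor:generic}}\label{app:gaps}

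\begin{lemma}[Polynomial lower bound on gaps]\label{lem:gaps}
Let $\mu_j$ be the Dirichlet eigenvalues of $-\Delta+V$ on $\Omega$, with $V$ as
in \eqref{eq:V}. Almost surely, $\mu_{j+1}-\mu_j\geq j^{-r-8}$ for all large $j$.
\end{lemma}

\begin{proof}
By Ky Fan's principle \cite{Fan}, $S_j(V):=\mu_1+\dots+\mu_j$ is the minimum of
the trace of the quadratic form of $-\Delta+V$ over $j$-dimensional subspaces.
In particular, $S_j$ is concave in $V$. We show that a small gap forces a large
second difference of $S_j$.

Suppose that $\mu_{j+1}-\mu_j\leq\delta$. Let $\psi_1,\psi_2,\dots$ be real
orthonormal eigenfunctions, extended by zero to the torus $(\R/2\pi\Z)^d$, and
let $f:=(\psi_j+\ri\psi_{j+1})^2$. Then $\|f\|_{L^1}=2$ and
$\|\nabla f\|_{L^1}\lesssim j^{1/d}$, uniformly in $V$. Convolution with a
Jackson kernel of degree $Cj^{1/d}$ changes $f$ by at most one in $L^1$, if $C$
is large. Therefore
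\[
\sum_{|n|_\infty\leq Cj^{1/d}}|\widehat f(n)|\gtrsim1.
\]
Hence one of the $O(j)$ functions $W=\cos(n\cdot x)$ or $W=\sin(n\cdot x)$ with
$|n|_\infty\leq Cj^{1/d}$ satisfies $|\int Wf|\geq c/j$, where $c>0$ is
independent of $j$ and $V$.

The number $|\int Wf|$ is the difference between the two eigenvalues of the
compression of $W$ to the span of $\psi_j$ and $\psi_{j+1}$. Let $e_-$ and $e_+$
be unit eigenvectors for the smaller and the larger eigenvalue. For $h>0$, we
use the span of $\psi_1,\dots,\psi_{j-1},e_\mp$ as a trial space for $V\pm hW$.
This gives
\[
S_j(V+hW)+S_j(V-hW)\leq2S_j(V)+2\delta-hc/j.
\]
With $h:=3j\delta/c$, we obtain
\begin{equation}\label{eq:second}
2S_j(V)-S_j(V+hW)-S_j(V-hW)\geq\delta.
\end{equation}

We now fix $W$ and bound the probability of \eqref{eq:second}. Condition on all
the random variables except one that multiplies $W$, and write $V=V_0+tW$. The
function $g(t):=S_j(V_0+tW)$ is concave on $\R$, with Lipschitz constant at most
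$j$. Its second difference is therefore nonnegative, and
\[
\int_\R\big(2g(t)-g(t+h)-g(t-h)\big)\rd t
=h^2\big(g'(-\infty)-g'(\infty)\big)\leq2jh^2.
\]
So \eqref{eq:second} holds on a set of $t$ of measure at most
$2jh^2/\delta\lesssim j^3\delta$. The density of $t$ is $O(j^{(r+d+1)/d})$.
Summing over $W$, we conclude that
\[
\mathbb P(\mu_{j+1}-\mu_j\leq\delta)\lesssim j^{r+6}\delta.
\]
The result follows from the Borel--Cantelli lemma with $\delta=j^{-r-8}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Fix $V$ satisfying the conclusion of Lemma \ref{lem:gaps}. Let
$\tau_i:=\pi^2/L_i^2$ and $d':=d+q-1$. The numbers
$\mu_j+\sum_{i<q}\tau_ik_i^2$ satisfy \eqref{eq:W} with $d'$ in place of $d$. By
Theorem \ref{thm:abstract} and Fubini's theorem, it is enough to show that they
satisfy \eqref{eq:S}, with $d'$ in place of $d$, for every $A$ and almost every
$(\tau_i)_{i<q}\in[1/A,A]^{q-1}$. We must count the pairs below $E$ at distance
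at most $sE^{(1-d')/2}$.

First suppose that $k_i=k_i'$ for all $i$. With finitely many exceptions, the
gaps between the $\mu_j\leq E$ are $\gtrsim E^{-d(r+8)/2}$. Since
$d'-1>d(r+8)$, only boundedly many $(j,j')$ occur when $E$ is large. These pairs
number $O(E^{(q-1)/2})=o(E^{d'/2})$.

Next suppose that $k_i\neq k_i'$ for some $i$. The remaining indices can be
chosen in $O(E^{d'-1})$ ways. Integrating first in $\tau_i$, we see that the
mean number of such pairs is
\[
\lesssim E^{d'-1}E^{(1-d')/2}\sum_{k<k'\lesssim E^{1/2}}\frac1{k'^2-k^2}
\lesssim E^{(d'-1)/2}\log^2E.
\]
By Markov's inequality and the Borel--Cantelli lemma, for almost every $(\tau_i)$
their number is $o(E^{d'/2})$ along $E=2^n$, for every integer $s$. For
$2^{n-1}<E\leq2^n$ we have $P(E,s)\leq P(2^n,2^{d'}s)$, and \eqref{eq:S} follows.
\end{proof}

\end{document}
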